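\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\A{{\mathbb A}}
\def\Gm{{\mathbb G}_m}
\def\tX{{\widetilde X}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}

\title{Hilbert's tenth problem for multiaffine equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give an algorithm which decides whether a polynomial of degree at most one in each variable has an integer zero. Such an equation either splits into finitely many smaller ones, or satisfies the integral Hasse principle up to a single quadratic reciprocity law. As an application, every multilinear form with coprime coefficients represents all integers. This answers a question of B\"ottcher and Fukshansky.
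\end{abstract}
\maketitle

\section{Introduction}
Hilbert's tenth problem asks for an algorithm that decides whether a polynomial equation has a solution in integers. Davis, Putnam, Robinson and Matiyasevich \cite{DPR,Mat} showed that there is none. The problem remains undecidable for equations of total degree four, while Siegel \cite{Sie} gave an algorithm for total degree two; see also \cite{GS}.

One can instead bound the degree in each variable separately. Every Diophantine equation reduces to a system of equations of the shapes $x=1$, $x=y$, $x+y=z$ and $xy=z$, each in distinct variables. Taking a sum of squares, we see that degree two in each variable already gives undecidability. This leaves the polynomials of degree at most one in each variable, which are called {\it multiaffine}, or multilinear.

B\"ottcher and Fukshansky \cite{BF} studied the homogeneous multiaffine polynomials from the point of view of Hilbert's problem, and solved the equation $F=b$ under coprimality hypotheses on the coefficients. Forst and Fukshansky \cite{FF} obtained search bounds for zeros over number fields. We know of no earlier decision procedure for integer zeros that covers the whole class. We give one here.

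\subsection{Multiaffine equations}
Our main result is the following.

\begin{theorem}\label{thm:main}
There is an algorithm which, given a multiaffine polynomial $f\in\Z[x_1,\ldots,x_n]$, decides whether $f$ has a zero in $\Z^n$.
\end{theorem}

Neither the number of variables nor the total degree is restricted. A substitution $x_i\mapsto a_i+Nx_i$ preserves the class, so congruence conditions may be imposed on the solution as well.

\subsection{Rigid polynomials}\label{ss:rigid}
Let $f$ be a multiaffine polynomial over a field $k$, and let $V(f)$ be the set of variables that occur in it. We call $f$ {\it full} if the product of all these variables is one of its monomials. A {\it decomposition} of $f$ is an expression
$$
f=h(F_1,\ldots,F_m),\qquad m\geq 2,
$$
where the $F_j$ are non-constant multiaffine polynomials over $k$ in pairwise disjoint sets of variables, and $h(u_1,\ldots,u_m)$ is a multiaffine polynomial over $k$ involving every $u_j$. We call $f$ {\it rigid} if it has a decomposition in which $h$ is full. Polynomials with integer coefficients are regarded as polynomials over $\Q$.

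A full polynomial does not vanish when all its arguments are large. So at a real zero of a rigid polynomial one of the $F_j$ is bounded, and the equation splits into finitely many smaller ones.

\begin{example}
The polynomial $(x_1+2x_2)(x_3x_4-x_5x_6)x_7+x_7+5$ is rigid, with $h=u_1u_2u_3+u_3+5$. Every reducible multiaffine polynomial is rigid, with $h=u_1u_2$.
\end{example}

\subsection{A local-global principle}
Let $X\subset\A^n_\Q$ be the hypersurface $f=0$, and let $X^\circ$ be its smooth locus. For an open subset $U\subset X^\circ$ and a prime $p$, write
$$
U[\infty]=U(\R),\qquad U[p]=U(\Q_p)\cap\Z_p^n .
$$

\begin{theorem}\label{thm:approx}
Suppose that a multiaffine polynomial $f\in\Z[x_1,\ldots,x_n]$ involves at least two variables and is not rigid. Then there is a class $\beta\in\Br(X^\circ)$ with $2\beta=0$ such that
\begin{enumerate}
\item $\beta$ vanishes on $X^\circ[p]$ for all but finitely many $p$;
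\item if points $P_v\in X^\circ[v]$, one for each place $v$ of $\Q$, satisfy $\sum_v\inv_v\beta(P_v)=0$, then $(P_p)_p$ is a limit of integer zeros of $f$ in $\prod_p\Z_p^n$.
\end{enumerate}
\end{theorem}

The class $\beta$ cannot be left out.

\begin{example}\label{ex:first}
Let $f=8(xy+yz+zx)+2x+3y+5z+1$. It is not rigid (see Lemma \ref{lem:hollow}), and it has smooth zeros over $\R$ and over every $\Z_p$. However,
$$
(8y+8z+2)(8x+8z+3)=8f+(8z)^2-2 .
$$
Every odd divisor of $(8z)^2-2$ is congruent to $\pm1$ modulo $8$, so $f$ has no integer zero.
\end{example}

\subsection{Multilinear forms}
A monomial of $f$ is {\it maximal} if it divides no other monomial of $f$.

\begin{theorem}\label{thm:onto}
Let $f\in\Z[x_1,\ldots,x_n]$ be non-constant and multiaffine. If the coefficients of its maximal monomials have greatest common divisor $1$, then $f(\Z^n)=\Z$.
\end{theorem}

By Example \ref{ex:first}, it is not enough to assume this for the coefficients of all the non-constant monomials. In a homogeneous polynomial every monomial is maximal, so we obtain the following.

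\begin{corollary}\label{cor:BF}
A homogeneous multiaffine polynomial of positive degree, whose integer coefficients have greatest common divisor $1$, represents every integer.
\end{corollary}

Whether such a form can miss an integer is the open problem posed in \cite[Section 1]{BF}. The corollary was proved there when the nonzero coefficients are pairwise coprime, and when the degree is $n-1$ and some two coefficients are coprime.

\subsection{Methods and earlier work}
We remove the variables one at a time by fibring $X$ over a line. The map is either a coordinate or a partial derivative of $f$. Each fibration has a section with only one finite pole, and we move this pole onto a single well chosen prime.

The treatment of Brauer classes follows the fibration method of Harari \cite{Har}. Colliot-Th\'el\`ene and Xu \cite{CTX} described the Brauer--Manin obstruction for integral points on affine quadrics, and Colliot-Th\'el\`ene and Harari \cite{CTH} treated families of homogeneous spaces. Searching simultaneously for a solution and for an obstruction is a familiar device; see for instance \cite{Poo}.

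We use chains of partial derivatives as coordinates. For the determinant of a matrix with variable diagonal these are nested principal minors. Lam and Pylyavskyy \cite{LP} used such minors as cluster coordinates, with Dodgson's identity as the exchange relation. Setting the members of such a chain equal to $1$ produces integer points, as in \cite{BF,Lor}.

\section{Background on Brauer groups}
All fields have characteristic zero. The facts in this section can be found in \cite{CTS}, unless another reference is given.

\subsection{Residues}
Let $Y$ be a smooth integral variety over $k$. Then $\Br(Y)$ is the subgroup of the torsion group $\Br(k(Y))$ formed by the classes with trivial residue along every prime divisor. We have $\Br(Y\times\A^1)=\Br(Y)$. Each class in $\Br(Y\times\Gm)$ can be written uniquely as
\begin{equation}\label{E:Gm}
\beta_0+(\xi,t),\qquad \beta_0\in\Br(Y),\quad \xi\in H^1(Y,\Q/\Z),
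\end{equation}
where $t$ is the coordinate on $\Gm$ and $\xi$ is the residue along $t=0$.

By Tsen's theorem, each class in $\Br(k(t))$ vanishes in $\Br(L(t))$ for some finite extension $L/k$. By Merkurjev's theorem \cite{Mer}, each $2$-torsion class in the Brauer group of a field is a sum of quaternion symbols.

\subsection{Local invariants}
For $Y$ smooth over $\Q$ and $\beta\in\Br(Y)$, the map $P\mapsto\inv_v\beta(P)\in\Q/\Z$ is locally constant on $Y(\Q_v)$. The points of a dense open subvariety are dense in $Y(\Q_v)$. We have $\Br(\Z_p)=0$, and the reciprocity law says that the invariants of a class in $\Br(\Q)$ sum to zero.

\begin{theorem}[{\cite[Th\'eor\`eme 2.1.1]{Har}, \cite[Th\'eor\`eme 1.3]{CT}}]\label{thm:Harari}
Let $Y$ be a smooth geometrically integral variety over $\Q$, with a model $\mathcal Y$ over some $\Z[1/N]$, and let $U\subset Y$ be a dense open subset. If $\beta\in\Br(U)$ does not lie in $\Br(Y)$, then for infinitely many primes $p$ it is nonzero at some point of $U(\Q_p)\cap\mathcal Y(\Z_p)$.
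\end{theorem}

For a geometrically integral affine hypersurface $X$ we write $\tX\to X$ for a resolution of singularities which is an isomorphism over $X^\circ$. Thus $\Br(\tX)\subset\Br(X^\circ)$. The second part of the next lemma is Harari's formal lemma, in the form that we need.

\begin{lemma}\label{lem:formal}
Let $X\subset\A^n_\Q$ be a geometrically integral hypersurface, and let $U\subset X^\circ$ be a dense open subset.
\begin{enumerate}
\item A class in $\Br(U)$ lies in $\Br(\tX)$ if and only if it vanishes on $U[p]$ for almost all $p$. It then vanishes on $X^\circ[p]$ for almost all $p$.
\item Let $B\subset\Br(U)$ be a finite subgroup and $S$ a finite set of places. Every character $B\to\Q/\Z$ which is trivial on $B\cap\Br(\tX)$ has the form $\beta\mapsto\sum_{p\in T}\inv_p\beta(P_p)$, where $T$ is a finite set of primes outside $S$ and $P_p\in U[p]$.
\end{enumerate}
\end{lemma}

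\begin{proof}
Extend $\tX\to\A^n_\Q$ to a proper morphism $\mathcal Y\to\A^n$ over some $\Z[1/N]$. For $p\nmid N$ we have $X^\circ[p]=X^\circ(\Q_p)\cap\mathcal Y(\Z_p)$. A class in $\Br(\tX)$ extends to $\mathcal Y$ after enlarging $N$, and so vanishes on these sets. The converse is Theorem \ref{thm:Harari}. This proves (1).

Consider the characters of $B$ which, for infinitely many $p$, are given by evaluation at a point of $U[p]$. Their sums form a subgroup $A$ of the finite character group, and every element of $A$ has the required form. A class killed by $A$ vanishes on $U[p]$ for almost all $p$, so it lies in $\Br(\tX)$. Now (2) follows by duality.
\end{proof}

\subsection{Hilbert sets}\label{ss:hilbert}
A {\it Hilbert set} in $\Q^r$ is the set of points at which finitely many given irreducible polynomials over $\Q(s_1,\ldots,s_r)$ remain defined and irreducible, and a given nonzero polynomial in the $s_i$ does not vanish. For $r=0$ it is the one point of $\Q^0$. Finite intersections of Hilbert sets are Hilbert sets.

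If $H'\subset\Q^{r+1}$ is a Hilbert set, then for all $\tau$ in a suitable Hilbert set of $\Q^r$ the slice $\{w:(\tau,w)\in H'\}$ contains a Hilbert set of $\Q$. To see this, regard the last parameter as one more variable and apply Gauss's lemma. A Hilbert set of $\Q$, and likewise any affine image of it, contains all but $O(M^{1/2}\log M)$ of the integers in $[1,M]$; see \cite[Section 3.4]{Ser}.

\section{Decompositions of multiaffine polynomials}

\subsection{Missing faces}
The factors of a multiaffine polynomial $f$ are multiaffine and involve disjoint sets of variables. For $J\subset V(f)$, the iterated derivative $\partial_Jf$ is nonzero exactly when some monomial of $f$ contains all the variables in $J$.

A {\it missing face} of $f$ is a minimal set $I\subset V(f)$ with $\partial_If=0$. It has at least two elements, and $f$ has a missing face unless it is full. We call $f$ {\it hollow} if $V(f)$ itself is a missing face. For $n$ variables, this means that $f$ has degree $n-1$ and contains all $n$ squarefree monomials of that degree.

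We call an arbitrary nonzero polynomial {\it full} if its total degree is the sum of its degrees in the separate variables. This extends the earlier definition. Degrees are additive in products, so every factor of a full polynomial is full.

\begin{lemma}\label{lem:hollow}
A hollow polynomial $f$ is not rigid, is absolutely irreducible, and is coprime to every full polynomial. For $x\in V(f)$, the derivative $\partial_xf$ is a nonzero constant if $|V(f)|=2$, and is otherwise hollow with variable set $V(f)\setminus\{x\}$.
\end{lemma}

\begin{proof}
Suppose that $f=h(F_1,\ldots,F_m)$ with $h$ full, over some extension of $k$. Then $\partial_{V(f)}f$ is a nonzero multiple of $\prod_j\partial_{V(F_j)}F_j$. So one of the factors vanishes, and then $\partial_{V(F_j)}f=0$ for the proper subset $V(F_j)$. This contradiction shows that $f$ is not rigid over any field, and in particular is absolutely irreducible. Since $f$ is not full, it divides no full polynomial. The last claim follows from the definition.
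\end{proof}

\subsection{Flexible polynomials}
We say that a missing face $I$ of $h$ is {\it anchored} if there is no non-constant polynomial $A$, with $V(A)\subset V(h)\setminus I$, which divides $\partial_jh$ for every $j\in V(h)\setminus V(A)$. We call $f$ {\it flexible} if it has a decomposition in which $h$ has an anchored missing face. Hollow polynomials are flexible.

\begin{lemma}\label{lem:dichotomy}
A multiaffine polynomial in at least two variables is rigid or flexible. Over $\Q$, a decomposition of one of the two kinds can be computed.
\end{lemma}

\begin{proof}
Start with the trivial decomposition $h=f$. If $h$ is not full, choose a missing face $I$. If $I$ is not anchored, let $A$ be a witness, and put $J=V(h)\setminus V(A)$, so that $J\supset I$.

Expand $h$ in the variables of $J$. The coefficient of each non-constant monomial is divisible by $A$. It is also multiaffine in the variables of $A$, so it is a constant multiple of $A$. Thus $h=AF+C$, where $F$ involves exactly the variables in $J$, and $C$ involves only variables of $A$.

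Replacing $h$ by $Au+C$, with $u$ a new variable standing for $F$, gives a new decomposition of $f$. It has fewer blocks because $|J|\geq2$, and it still has at least two. So the process stops. It is effective, since the candidates for $A$ are found by factoring a derivative of $h$.
\end{proof}

The next lemma drives all our inductions.

\begin{lemma}\label{lem:peel}
Let $f$ be flexible over $k$ and not hollow. Then there is a variable $y\in V(f)$ such that
\begin{enumerate}
\item $f$ is flexible as a polynomial over $k(y)$ in the remaining variables;
\item $f|_{y=\theta}$ is non-constant for every $\theta\in\bar k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f=h(F_1,\ldots,F_m)$, and let $I$ be an anchored missing face of $h$.

We first show that (2) holds for every variable. Suppose that $h|_{u_j=\theta}$ is constant, so that $h=(u_j-\theta)h'+\mathrm{const}$. Since $h'=\partial_jh$ is non-constant, we have $\theta\in k$. If $u_j\notin I$, then $A=u_j-\theta$ shows that $I$ is not anchored. If $u_j\in I$, then $\partial_{I\setminus\{u_j\}}h=(u_j-\theta)\partial_Ih=0$, against the minimality of $I$. So $h|_{u_j=\theta}$ is never constant. Specializing a variable of $F_j$ either leaves $F_j$ non-constant or specializes $u_j$, and (2) follows.

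If some $F_j$ involves at least two variables, let $y$ be one of them. The same decomposition then proves (1), because $I$ remains anchored over $k(y)$ by Gauss's lemma.

Otherwise each $F_j$ is an affine function of one variable, and we may assume that $h=f$. We have $I\neq V(f)$ since $f$ is not hollow. Let $c_1,\ldots,c_l$ be the irreducible factors of $\gcd(\partial_jf:j\in I)$. Their variable sets are disjoint from each other and from $I$. Up to scalars, the candidates for $A$ in the definition are the products of some of the $c_i$.

Apply the definition to $c_1\cdots c_l$, remove a factor that fails to divide one of the relevant derivatives, and repeat. This numbers the factors so that for each $i$ there is a variable
$$
j_i\notin V(c_i)\cup\cdots\cup V(c_l)\qquad\text{with}\qquad c_i\nmid\partial_{j_i}f .
$$
Choose $y\in V(c_l)$ if $l\geq1$, and any $y\notin I$ if $l=0$. No $j_i$ equals $y$. Over $k(y)$ the set $I$ is still a missing face. By Gauss's lemma the irreducible factors of the gcd are still the $c_i$, except that $c_l$ is dropped if $V(c_l)=\{y\}$, and the displayed non-divisibilities persist. For a product $A$ of some of these factors, the least index $i$ occurring in it gives $j_i\notin V(A)$ with $A\nmid\partial_{j_i}f$. So $I$ is anchored over $k(y)$.
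\end{proof}

\begin{example}
Let $f=zw(u+v)+xz+w+1$ and $I=\{u,v\}$. Here $c_1=w$, $j_1=x$ and $c_2=z$, $j_2=w$, so the lemma selects the variable $z$. The choice matters: over $k(w)$ the polynomial $f=z\,(w(u+v)+x)+(w+1)$ is rigid.
\end{example}

\begin{corollary}\label{cor:irred}
A flexible polynomial is absolutely irreducible.
\end{corollary}

\begin{proof}
The hollow case is in Lemma \ref{lem:hollow}. Otherwise, by Lemma \ref{lem:peel}(1) and induction, a factorization over $\bar k$ would have a non-constant factor in $\bar k[y]$. This is excluded by Lemma \ref{lem:peel}(2).
\end{proof}

Solving $f=0$ for one variable identifies a dense open subset of $X$ with an open subset of affine space. In particular $X^\circ$ has $k$-points, and $\Br(k)$ embeds in $\Br(\tX)$.

\section{The Brauer group of a flexible hypersurface}

\subsection{The exchange relation}\label{ss:exchange}
Let $f$ be hollow in $n\geq3$ variables. Single out two variables $x,y$, write $z$ for the others, and expand
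$$
f=axy+bx+cy+d,\qquad a,b,c,d\in k[z].
$$
Put $t=\partial_xf=ay+b$ and $\Delta=bc-ad$. The polynomial $\Delta$ is the Rayleigh difference of $f$; see \cite{Bra}. On $X$ we have the exchange relation
$$
(ay+b)(ax+c)=\Delta .
$$
Let $Y=\{a\neq0\}\subset\A^{n-2}$. The functions $(t,z)$ identify the open subset $\{at\neq0\}$ of $X$ with $\Gm\times Y$, the inverse being
\begin{equation}\label{E:chart}
y=\frac{t-b}{a},\qquad x=\frac{\Delta/t-c}{a}.
\end{equation}

Both $b$ and $c$ contain the product of all the $z$ variables. By Lemma \ref{lem:hollow}, $a$ is hollow in these variables if $n\geq4$, and is a nonzero constant if $n=3$. So $\Delta$ is full, has degree two in each $z$ variable, and is coprime to $a$. Giving general values in $k$ to all but one of the $z$ variables, we find a point
\begin{equation}\label{E:point}
z^0\in Y(L)\quad\text{with}\quad\Delta(z^0)=0,\qquad [L:k]\leq2 .
\end{equation}

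\begin{example}
In Example \ref{ex:first} we have $t=8y+8z+2$ and $\Delta=64z^2-2$, so $L=\Q(\sqrt2)$. The obstruction found there comes from the symbol $(2,t)$.
\end{example}

\subsection{At most one class}

\begin{proposition}\label{prop:Br}
If $f$ is flexible over $k$, then $\Br(\tX)/\Br(k)$ has order at most two.
\end{proposition}

\begin{proof}
We use induction on the number $n$ of variables. For $n=2$ the polynomial is hollow, so $X\cong\A^1$ and the group is trivial.

\smallskip\noindent{\bf Case 1: $f$ is not hollow.}
Choose $y$ as in Lemma \ref{lem:peel}. The generic fibre $\tX'$ of $y:\tX\to\A^1$ resolves a flexible hypersurface over $k(y)$. It suffices to show that $\Br(\tX)/\Br(k)$ embeds in $\Br(\tX')/\Br(k(y))$.

Suppose that $\beta\in\Br(\tX)$ is the pullback of $\gamma\in\Br(k(y))$, and let $M$ be a closed point of $\A^1$. By Lemma \ref{lem:peel}(2), the specialization of $f$ at $M$ involves some variable $x$. Choose values in $k$ for the variables other than $x,y$ at which $\partial_xf$ is nonzero at $M$. Solving for $x$ gives a section of $X^\circ\to\A^1$ over the local ring of $M$. Pulling back $\beta$ along it shows that $\gamma$ is unramified at $M$. Hence $\gamma\in\Br(\A^1)=\Br(k)$.

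\smallskip\noindent{\bf Case 2: $f$ is hollow and $n\geq3$.}
Restrict $\beta\in\Br(\tX)$ to $\Gm\times Y$, and write it as $\beta_0+(\xi,t)$ as in \eqref{E:Gm}. The functions $(y,z)$ identify $\{t\neq0\}\subset X$ with the complement in $\A^{n-1}$ of the irreducible divisor $ay+b=0$, and $\xi$ is the residue along this divisor. If $\xi=0$, then $\beta\in\Br(\A^{n-1})=\Br(k)$. So we must show that the group $\Xi$ of classes $\xi$ that occur has order at most two.

Let $z^0$ be a point of $Y$, over any field $K\supset k$, with $\Delta(z^0)=0$. Setting $z=z^0$ in \eqref{E:chart} gives a point of $X(K[[t]])$, which lifts to $\tX$ by properness. The pullback $\beta_0(z^0)+(\xi(z^0),t)$ is therefore unramified, and so
\begin{equation}\label{E:vanish}
\xi(z^0)=0 .
\end{equation}
If every element of $\Xi$ vanishes over $\bar k$, then $\Xi\subset H^1(k,\Q/\Z)$. By \eqref{E:point} and \eqref{E:vanish} it is killed by an extension of degree at most two, and we are done.

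Now suppose that some $\xi\in\Xi$ has order $e\geq2$ over $\bar k$. Then $n\geq4$, and by Kummer theory $\xi$ corresponds to the cover of $Y_{\bar k}$ given by $a^{1/e}$. Let $g$ be an irreducible factor of $\Delta$ over $\bar k$, and let $K$ be the function field of $\{g=0\}$. By \eqref{E:vanish}, $a$ is an $e$-th power in $K$.

For any variable $z_1$, write $a=a_1z_1+a_0$. The coefficient $a_1$ is hollow or a nonzero constant, so it is coprime to every full polynomial, and in particular to $g$. If $g$ did not involve $z_1$, then $a$ would have a simple pole at the place $z_1=\infty$ of $K$. So $g$ involves every $z$ variable.

Let $z_2$ be any one of them, let $z_1$ be another, and put $\delta=\deg_{z_2}g\in\{1,2\}$. Then $K$ has degree $\delta$ over $\bar k(z_3,\ldots)(z_1)$. Let $\nu$ be a normalized valuation of $K$ above $z_1=\infty$, so that $1\leq-\nu(z_1)\leq\delta$. Since $g$ is full, its leading coefficient $g_1$ with respect to $z_1$ is full and has degree $\delta$ in $z_2$. It follows that $z_2$ is integral at $\nu$, and that its residue is a root of $g_1$. As $a_1$ is coprime to $g_1$, we get $\nu(a_1)=0$, and hence $\nu(a)=\nu(z_1)$. So $e$ divides $\nu(z_1)$, which forces $e=\delta=2$.

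Thus $g$ has degree two in every variable, and $\Delta$ is absolutely irreducible. Applying \eqref{E:vanish} at the generic point of $\{\Delta=0\}$, we see that $\Xi$ contains no nonzero class from $H^1(k,\Q/\Z)$. So $\Xi$ embeds in $H^1(Y_{\bar k},\Q/\Z)$, where its only nonzero element is the class of $a^{1/2}$.
\end{proof}

\section{Approximation by integer zeros}\label{sec:approx}

\subsection{A statement with parameters}
Each step of the induction turns a function on $X$ into a parameter. We therefore work over $k=\Q(s_1,\ldots,s_r)$, where $r\geq0$.

A {\it base ring} is a ring $R=\Z[s_1,\ldots,s_r][1/E]$ with $E$ a nonzero polynomial. To {\it shrink} $R$ is to replace $E$ by a nonzero multiple. A {\it specialization} is a homomorphism $\tau:R\to\Q$. We identify it with a point of $\Q^r$, and indicate base change along it by a subscript.

For a finite set $S$ of places containing $\infty$, let $\Z_S$ be the ring of rational numbers that are integral outside $S$. We say that $S$ is {\it adapted} to $\tau$ if $\tau(R)\subset\Z_S$.

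\begin{proposition}\label{prop:induction}
Let $f$ be flexible over $k$. There exist a base ring $R$ containing the coefficients of $f$, a non-empty open subscheme $U$ of $X=\{f=0\}\subset\A^n_R$ which is smooth over $R$, a finite subgroup $B\subset\Br(U)$, and a Hilbert set $H\subset\Q^r$, with the following property.

Let $\tau\in H$ be a specialization, let $S$ be adapted to $\tau$, and let $P_v\in U_\tau(\Q_v)$, for $v\in S$, satisfy
\begin{equation}\label{E:orth}
\sum_{v\in S}\inv_v\beta(P_v)=0\qquad\text{for all }\beta\in B .
\end{equation}
Then $f_\tau$ has zeros in $\Z_S^n$ which are arbitrarily close to $P_q$ for all primes $q\in S$ simultaneously.
\end{proposition}

The property is preserved when $R$ is shrunk. We argue by induction on $n=|V(f)|$. For $n=2$ we can choose $R$ so that $X\cong\A^1_R$. With $U=X$ and $B=0$, the claim is then the Chinese remainder theorem.

Let $n\geq3$. The plan is as follows. In Section \ref{ss:sections} we fibre $X$ over a line and construct two sections, which we use in Section \ref{ss:data} to define $B$. Section \ref{ss:real} moves the real point into an unbounded region. Section \ref{ss:fibre} selects a fibre, and Section \ref{ss:local} checks that the inductive hypothesis applies to it.

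\subsection{A fibration with two sections}\label{ss:sections}
We define a function $w$ on $X$, and a flexible polynomial $f'$ over $k(w)$ in $n-1$ variables.
\begin{itemize}
\item[(A)] If $f$ is not hollow, let $y$ be as in Lemma \ref{lem:peel} and let $x$ be any other variable. Put $w=y$ and $f'=f$.
\item[(B)] If $f$ is hollow, let $x,y$ be any two variables. Put $w=\partial_xf$. Let $f'=\partial_xf-w$, a hollow polynomial in the variables other than $x$.
\end{itemize}
In both cases the generic fibre of $w:X\to\A^1$ is the hypersurface $f'=0$. In case (B) one recovers $x$ as $-f|_{x=0}/w$.

\begin{lemma}\label{lem:sections}
Let $U\subset X_k$ be a dense open subset. There exist $\theta\in k$, a finite extension $L/k$, and rational sections $\sigma\in U(k(w))$ and $\rho\in U(L(w))$ of $w$ such that, with $t=w-\theta$,
\begin{enumerate}
\item the coordinates of $\sigma$ lie in $k[t,t^{-1}]$;
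\item the coordinates of $\rho$ have no pole at $t=0$.
\end{enumerate}
In case (B) we can take $\theta=0$.
\end{lemma}

\begin{proof}
Give the variables other than $x,y$ general values in $k$. The equation becomes $(ay+b)x+(cy+d)=0$ with $(a,b)\neq(0,0)$, and the curve $x=-(cy+d)/(ay+b)$ meets $U$. In case (A), take $\theta=-b/a$ if $a\neq0$, and $\theta=0$ otherwise. In case (B) we have $a\neq0$ and $w=ay+b$, and we take $\theta=0$. Either way $y\in k[t]$ and $ay+b$ is a unit of $k[t,t^{-1}]$. This gives $\sigma$.

In case (A), the polynomial $f|_{y=\theta}$ involves some variable $x'$. Give the variables other than $x',y$ general values in $k$, and solve for $x'$. The solution is regular at $y=\theta$, which gives $\rho$ with $L=k$.

In case (B), take $z^0$ and $L$ as in \eqref{E:point}, and substitute $z=z^0+t\zeta$ in \eqref{E:chart}. Since $\Delta(z^0)=0\neq a(z^0)$, the result is regular at $t=0$. The functions $(t,\zeta)$ are birational coordinates on $X_L$, so for general $\zeta\in L^{n-2}$ this section meets $U$.
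\end{proof}

\subsection{The ring and the classes}\label{ss:data}
Let $R',U',B',H'$ be given by the inductive hypothesis for $f'$, with parameters $s_1,\ldots,s_r,w$. Choose $\theta,L,\sigma,\rho$ by Lemma \ref{lem:sections}, so that both sections lie in the generic fibre of $U'$. Using Tsen's theorem, enlarge $L$ so that it is Galois over $k$ and
\begin{equation}\label{E:Tsen}
\sigma^*\beta=\rho^*\beta=0\quad\text{in }\Br(L(w))\qquad\text{for all }\beta\in B' .
\end{equation}

Choose a base ring $R$, containing $\theta$ and the coefficients of $f$, with the following properties.
\begin{itemize}
\item The integral closure $R_L$ of $R$ in $L$ is finite \'etale over $R$.
\item The coordinates of $\sigma$ lie in $R[t,t^{-1}]$. Those of $\rho$ lie in $R_L[t][1/D]$ for some $D\in R_L[t]$ with $D(0)=1$.
\item Every $f_\tau$ is absolutely irreducible and involves $x$ and $y$. In case (B), also $\partial_x\partial_yf_\tau\neq0$.
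\end{itemize}
Next shrink $R'$ so that it contains $R[t,t^{-1}]$, and put $R'_L=R'\otimes_RR_L$. Shrinking further, we arrange that $D$ is a unit of $R'_L$, that $\sigma\in U'(R')$ and $\rho\in U'(R'_L)$, and that \eqref{E:Tsen} holds in $\Br(R'_L)$.

The hypersurface $f'=0$ over $R'$ is now the preimage in $X$ of the open set $\operatorname{Spec}R'\subset\A^1_R$. So $U=U'$ is an open subscheme of $X$, smooth over $R$. Let $B\subset\Br(U)$ be the finite group generated by the classes
\begin{equation}\label{E:classes}
\beta,\qquad w^*\sigma^*\beta,\qquad(\chi,t),
\end{equation}
where $\beta$ runs over $B'$ and $\chi$ over the characters of $\Gal(L/k)$.

Finally, by Section \ref{ss:hilbert} we can choose $H$ so that two things hold for each specialization $\tau\in H$. First, $L_\tau=R_L\otimes_{R,\tau}\Q$ is a field. It is then Galois over $\Q$, with group $\Gal(L/k)$. Second, for all $w_0$ in a Hilbert set of $\Q$, the point $(\tau,w_0)$ is a specialization of $R'$ lying in $H'$.

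From now on, fix $\tau$, $S$ and points $P_v$ as in the proposition. Note that $L_\tau$ is unramified outside $S$.

\subsection{The real place}\label{ss:real}
Let $\Omega$ be the connected component of $X_\tau^\circ(\R)$ that contains $P_\infty$. We claim that $t$ is unbounded on $\Omega$.

Since $\Omega$ is Zariski dense in $X_\tau$, it has a point at which $\partial_xf_\tau\neq0$, and in case (B) also $\partial_x\partial_yf_\tau\neq0$. Keep the variables other than $x,y$ fixed. Move $y$ along a half-line on which $|\partial_xf_\tau|$ does not decrease, and solve for $x$. This path stays in $X_\tau^\circ(\R)$, and $|t|$ tends to infinity along it. The claim follows.

The semialgebraic set $\Omega\cap U_\tau(\R)$ is dense in $\Omega$ and has finitely many components. So it has a component $W_\infty$ such that $t(W_\infty)$ contains a half-line. The function $t$ has constant sign on $W_\infty$.

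Replace $P_\infty$ by a point of $W_\infty$. This changes the left side of \eqref{E:orth} by a character which is trivial on the classes that extend to $X_\tau^\circ$. By Lemma \ref{lem:formal}(2), we can restore \eqref{E:orth} by adding to $S$ finitely many primes $q$, with points $P_q\in U_\tau[q]$. It is enough to prove the proposition for the enlarged set, since a zero close to these new points is integral at the new primes. So we assume that $P_\infty\in W_\infty$.

\subsection{Choosing a fibre}\label{ss:fibre}
For each prime $q\in S$, fix an arbitrarily small open neighbourhood $W_q\subset U_\tau(\Q_q)$ of $P_q$ on which all the classes in $B$ are constant. Since $t:U_\tau\to\A^1$ is smooth, the set $t(W_q)$ is open. Put
$$
\eta=\pm\prod_{q\in S\setminus\{\infty\}}q^{\ord_qt(P_q)}\in\Z_S^\times,
$$
with the sign of $t(P_\infty)$. Each $t(P_q)/\eta$ is a $q$-adic unit. So there are a modulus $N$, composed of primes in $S$, and a class $\kappa\in(\Z/N)^\times$, such that every large prime $p\equiv\kappa\pmod N$ satisfies
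\begin{equation}\label{E:close}
\eta p\in t(W_v)\qquad\text{for all }v\in S .
\end{equation}

Take such a prime $p$, and a character $\chi$ of $\Gal(L_\tau/\Q)$. By \eqref{E:close} and \eqref{E:orth}, the invariants of $(\chi,\eta p)\in\Br(\Q)$ at the places of $S$ sum to zero. Its invariants outside $S\cup\{p\}$ vanish. By reciprocity so does its invariant at $p$, which means that $\chi$ kills the Frobenius element of $p$.

This holds for all $\chi$, so $p$ splits completely in the maximal abelian subextension of $L_\tau$. In particular, $\kappa\in\Gal(\Q(\mu_N)/\Q)$ is trivial on $L_\tau\cap\Q(\mu_N)$. By Chebotarev's theorem, a positive proportion of all primes are therefore congruent to $\kappa$ and split completely in $L_\tau$.

By the estimate in Section \ref{ss:hilbert}, we can choose such a prime $p\notin S$ for which \eqref{E:close} holds and
$$
\tau'=(\tau,\ \tau(\theta)+\eta p)
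$$
is a specialization of $R'$ lying in $H'$. The variety $U'_{\tau'}$ is the fibre $t=\eta p$ of $U_\tau$.

\subsection{Local points on the fibre}\label{ss:local}
Fix an embedding $L_\tau\subset\Q_p$. Let $S'\supset S\cup\{p\}$ be adapted to $\tau'$, and put $T=S'\setminus(S\cup\{p\})$. We choose points $Q_v\in U'_{\tau'}(\Q_v)$ for $v\in S'$ as follows.
\begin{itemize}
\item For $v\in S$, let $Q_v$ be a point of $W_v$ with $t(Q_v)=\eta p$.
\item Let $Q_p=\rho(\tau')$. Its coordinates lie in $\Z_p$, because $R_L$ maps into $\Z_p$ and $D(\eta p)\equiv1\pmod p$.
\item For $q\in T$, let $Q_q=\sigma(\tau')$. Its coordinates lie in $\Z_q$, because $\eta p$ is a $q$-adic unit.
\end{itemize}

Let $\beta\in B'$, and put $\gamma=\beta(\sigma(\tau'))\in\Br(\Z_{S'})$. By \eqref{E:Tsen}, both $\gamma$ and $\beta(Q_p)$ have invariant zero at $p$. For $v\in S$, the image of $\gamma$ in $\Br(\Q_v)$ is the value of $w^*\sigma^*\beta$ at $Q_v$, and hence also at $P_v$. So \eqref{E:orth} gives $\sum_{v\in S}\inv_v\gamma=0$, and reciprocity gives $\sum_{q\in T}\inv_q\gamma=0$. Therefore
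$$
\sum_{v\in S'}\inv_v\beta(Q_v)=\sum_{v\in S}\inv_v\beta(P_v)+\inv_p\beta(Q_p)+\sum_{q\in T}\inv_q\gamma=0 .
$$

The inductive hypothesis now gives a zero of $f'_{\tau'}$ over $\Z_{S'}$ which is close to $Q_q$ for every prime $q\in S'$. By Section \ref{ss:data} this is a zero of $f_\tau$ in $\Z_{S'}^n$. If it is close enough, it is integral at $p$ and at the primes of $T$, and it lies in $W_q$ for each prime $q\in S$. This proves Proposition \ref{prop:induction}. \qed

\subsection{Proof of Theorem \ref{thm:approx}}
Variables that do not occur in $f$ can be ignored. By Lemma \ref{lem:dichotomy}, $f$ is flexible. By Proposition \ref{prop:Br}, the group $\Br(\tX)$ is generated by $\Br(\Q)$ and one class $\beta$ with $2\beta\in\Br(\Q)$. Subtracting its value at a rational point of $X^\circ$, we get $2\beta=0$. Part (1) follows from Lemma \ref{lem:formal}(1).

Let $(P_v)$ be as in (2). By reciprocity, $\sum_v\inv_v\alpha(P_v)=0$ for every $\alpha\in\Br(\tX)$. Take $R,U,B$ from Proposition \ref{prop:induction} with $r=0$, and put $B_0=B\cap\Br(\tX)$. Let $S$ be an adapted set which contains the primes at which we wish to approximate, and is so large that $B_0$ vanishes on $X^\circ[p]$ for $p\notin S$.

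Move each $P_v$ with $v\in S$ slightly, so that it lies in $U[v]$. The sum in \eqref{E:orth} vanishes for the classes in $B_0$. By Lemma \ref{lem:formal}(2) we can make it vanish on all of $B$, by adding primes $q$ to $S$ with points in $U[q]$. Proposition \ref{prop:induction} then gives a zero in $\Z_S^n$ which is close to an integral point at every prime of $S$. This zero lies in $\Z^n$. \qed

\section{The algorithm}

\subsection{Certificates}\label{ss:cert}
We use two theorems from logic. By Ax \cite{Ax}, one can decide whether a first-order sentence about valued fields holds in $\Q_p$ for all primes $p$. For a given integer $N$, the condition $p\mid N$ says that $N$ is not a unit of the valuation ring. So one can also decide whether a sentence holds for one given prime, or for all $p\nmid N$. By Tarski's theorem, the first-order theory of $\R$ is decidable.

Let $f\in\Z[x_1,\ldots,x_n]$ be flexible, with $x_1\in V(f)$. Consider an integer $N\geq1$ and a finite, possibly empty, list of pairs $(g_i,g'_i)$ of integer polynomials, none divisible by $f$. Let $U\subset X^\circ$ be the dense open set on which $\partial_1f$ and all the $g_i,g_i'$ are nonzero. For $P\in U(\Q_v)$, define a product of Hilbert symbols
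$$
\varepsilon_v(P)=\prod_i\bigl(g_i(P),g'_i(P)\bigr)_v\in\{\pm1\}.
$$
We call these data a {\it certificate} if
\begin{itemize}
\item[(C1)] $\varepsilon_p=1$ on $U[p]$ for every prime $p\nmid N$;
\item[(C2)] there is no choice of points $P_v\in U[v]$, for $v=\infty$ and for the primes $v\mid N$, such that $\prod_v\varepsilon_v(P_v)=1$.
\end{itemize}

A Hilbert symbol equals $1$ exactly when the corresponding conic has a point. So (C1) is one first-order sentence, required for all $p\nmid N$. Condition (C2) is determined by finitely many sentences about $\R$ and individual fields $\Q_p$. Thus we can decide whether given data form a certificate.

\begin{lemma}\label{lem:cert}
If $f$ has a certificate, then no integer zero of $f$ lies in $X^\circ$. If $f$ has no integer zero, then it has a certificate.
\end{lemma}

\begin{proof}
Given a certificate, let $\alpha=\sum_i(g_i,g'_i)\in\Br(U)$. By (C1) and Lemma \ref{lem:formal}(1), $\alpha$ extends to $X^\circ$. Suppose that $P$ is an integer zero in $X^\circ$. For each $v$ choose $P_v\in U[v]$ so close to $P$ that $\inv_v\alpha(P_v)=\inv_v\alpha(P)$. These invariants sum to zero by reciprocity, and vanish at the primes $p\nmid N$ by (C1). This contradicts (C2).

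Now suppose that $f$ has no integer zero. Let $\beta$ be the class constructed in the proof of Theorem \ref{thm:approx}, which applies to every flexible $f$. By Merkurjev's theorem, $\beta=\sum_i(g_i,g'_i)$ in $\Br(\Q(X))$. Multiplying the entries by squares, we can take them to be integer polynomials.

Choose $N$ so that, for $p\nmid N$, the class $\beta$ vanishes on $X^\circ[p]$ and $f$ is non-constant modulo $p$. Then (C1) holds. Moreover $X^\circ[p]$ is non-empty for $p\nmid N$. Indeed, some derivative $\partial_jf$ is nonzero modulo $p$. Being multiaffine, it takes a unit value, and we can solve for $x_j$. If (C2) failed, we would therefore obtain points at all places with $\sum_v\inv_v\beta(P_v)=0$, and Theorem \ref{thm:approx} would give an integer zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The algorithm is recursive in the number of variables occurring in $f$. Denominators are cleared whenever they appear. With at most one variable the problem is trivial. Otherwise, compute a decomposition $f=h(F_1,\ldots,F_m)$ as in Lemma \ref{lem:dichotomy}.

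\smallskip\noindent{\bf Case 1: $h$ is full.}
Rescale the $F_j$ so that they have integer coefficients. Let $a$ be the coefficient of $u_1\cdots u_m$ in $h$. Choose $C\geq1$ so that $C|a|$ is at least the sum of the absolute values of the other coefficients. Then $h$ has no real zero with all $|u_j|>C$.

The $F_j$ involve disjoint sets of variables. Hence $f$ has an integer zero if and only if, for some $j$ and some integer $c$ with $|c|\leq C$, both
$$
F_j-c\qquad\text{and}\qquad h(F_1,\ldots,F_{j-1},c,F_{j+1},\ldots,F_m)
$$
have integer zeros. These polynomials are multiaffine and have fewer variables than $f$, so the condition can be tested recursively.

\smallskip\noindent{\bf Case 2: $h$ has an anchored missing face.}
Let $x_1\in V(f)$, and test recursively whether $f|_{x_1=0}$ has an integer zero. If it does, then so does $f$.

If it does not, then $\partial_1f$ is nonzero at every integer zero of $f$, since otherwise we could change the first coordinate of that zero to $0$. So all integer zeros lie in $X^\circ$. Now search in parallel for an integer zero and for a certificate. By Lemma \ref{lem:cert}, exactly one of the two searches succeeds. \qed

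\section{Multilinear forms}

\subsection{Torus charts}
Let $x_1\cdots x_d$ be a maximal monomial of a non-constant multiaffine polynomial $f$ with integer coefficients. Let $a$ be its coefficient, and write $y$ for the remaining variables. Put $t_j=\partial_{j+1}\cdots\partial_df$ for $0\leq j\leq d$. Then $t_d=f$, and $t_0=a$ by maximality.

\begin{lemma}\label{lem:torus}
Over $\Z[1/a]$, the functions $(t_1,\ldots,t_{d-1},y)$ identify the open subset $\{t_1\cdots t_{d-1}\neq0\}$ of $X$ with $\Gm^{d-1}\times\A^{n-d}$. In particular, $f$ has an integer zero if $a=\pm1$, and $X^\circ[p]$ is non-empty if $p\nmid a$.
\end{lemma}

\begin{proof}
We have $t_j=t_{j-1}x_j+(\text{a polynomial in }x_1,\ldots,x_{j-1},y)$. Given $y$, units $t_1,\ldots,t_{d-1}$ and $t_d=0$, we can therefore solve uniquely for $x_1,\ldots,x_d$ in turn.
\end{proof}

\subsection{Proof of Theorem \ref{thm:onto}}
Subtracting a constant from $f$ does not affect the hypothesis, so it is enough to find a zero. We use induction on the number of variables. With one variable we have $f=\pm x+c$.

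\smallskip\noindent{\bf Case 1: $f$ is rigid.}
Write $f=h(F_1,\ldots,F_m)$ with $h$ full. Normalize each $F_j$ to be a primitive integer polynomial with no constant term. The products of distinct subsets of the $F_j$ are primitive and have no monomials in common, so $h$ has integer coefficients.

The maximal monomials of $f$ are the products of maximal monomials of $F_1,\ldots,F_m$. Hence the coefficient of $u_1\cdots u_m$ in $h$ is $\pm1$, and each $F_j$ satisfies the hypothesis of the theorem. By Lemma \ref{lem:torus}, $h$ has an integer zero. By induction each $F_j$ takes every integer value. So $f$ has an integer zero.

\smallskip\noindent{\bf Case 2: $f$ is not rigid.}
For every prime $p$ there is a maximal monomial whose coefficient is prime to $p$. By Lemma \ref{lem:torus}, all the sets $X^\circ[v]$ are non-empty. Let $\beta$ be as in Theorem \ref{thm:approx}. If $\beta\in\Br(\Q)$, then its invariants sum to zero and we are done. Otherwise, since $2\beta=0$, it suffices to show that $\beta$ takes two values on some $X^\circ[v]$.

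Applying \eqref{E:Gm} repeatedly on the chart of a maximal monomial, we can write
\begin{equation}\label{E:expand}
\beta=\gamma+\sum_j(c_j,t_j)+\sum_{i<j}e_{ij}\,(t_i,t_j),
\end{equation}
with $\gamma\in\Br(\Q)$, $c_j\in\Q^\times$ and $e_{ij}\in\Z/2$. On the real points of the chart, this is a polynomial function over $\Z/2$ of the signs of the $t_j$, with quadratic part given by the $e_{ij}$. If some $e_{ij}$ is nonzero, then $\beta$ takes two values on $X^\circ[\infty]$.

So assume that the $e_{ij}$ vanish on every chart, and fix one chart. Since $\beta\notin\Br(\Q)$, some $c_j$ is not a square. Let $p$ be a prime which ramifies in $\Q(\sqrt{c_j})$, and let $K$ be the maximal unramified extension of $\Q_p$. Then $c_j$ is not a square in $K$. So $\beta$ has a nontrivial residue over $K$, and is nonzero in $\Br(K(X))$.

Now expand $\beta$ as in \eqref{E:expand} on the chart of a maximal monomial whose coefficient is prime to $p$, with coordinates $t'_i$ and constants $c'_i$. Since $\Br(K)=0$, some $c'_i$ is not a square in $K$. The extension $\Q_p(\sqrt{c'_i})$ is then ramified, so the symbol $(c'_i,\cdot)_p$ is nontrivial on $\Z_p^\times$. Let $t'_i$ range over $\Z_p^\times$, and set the other coordinates of the chart equal to $1$. By Lemma \ref{lem:torus} these points lie in $X^\circ[p]$, and $\beta$ takes two values on them. \qed

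\section{Problems}
The usual reductions between solvability in integers and in nonnegative integers do not preserve the class of single multiaffine equations in the direction we would need, since they use sums of four squares.

\begin{problem}
Is it decidable whether a multiaffine polynomial has a zero in nonnegative integers?
\end{problem}

Systems of arbitrarily many multiaffine equations are undecidable, as we saw in the introduction.

\begin{problem}
Is solvability in integers decidable for systems of two multiaffine equations?
\end{problem}

Theorem \ref{thm:main} implies that the least zero of a solvable multiaffine equation is bounded by a computable function of the equation. Our proof gives no explicit bound of this kind, and no bound on the running time.

\begin{problem}
Find an explicit search bound, and determine the complexity of the decision problem in Theorem \ref{thm:main}.
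\end{problem}

\end{document}
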